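# Self-organized criticality for finite-range forest fires above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the forest fire dynamics on the edges of length at most $L$ in $\mathbb Z^d$, $d\ge7$, started from the empty graph. For large $L$ and all lightning rates $e^{-L^{1/100}}\le\lambda\le 1/L$, the system moves to within order $\lambda$ of criticality and stays there. After the gelation time the cluster size has tail $k^{-1/2}$ up to $k\asymp\lambda^{-2}$, and the connection probability decays like $|x|^{2-d}$ up to distance $L\lambda^{-1/2}$. As $L\to\infty$, the cluster size distribution converges to the solution of the critical forest fire equations of Ráth and Tóth.

## 1 Introduction

### 1.1 Context

In percolation, power laws appear only if the density is tuned to its critical value. Drossel and Schwabl [DS] proposed that slow growth combined with rare lightning does this tuning by itself. Ráth and Tóth [RT] proved this on the complete graph. They singled out the corresponding question on $\mathbb Z^d$, as the lightning rate tends to zero, as the main open problem. Physicists expect mean field exponents for $d>6$ [CFO].

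The closest earlier results are the following.

- Dürre [D] constructs the site model on $\mathbb Z^d$ for positive lightning rates.
- Kiss, Manolescu and Sidoravicius [KMS] show that on $\mathbb Z^2$ there is no process, started empty, in which exactly the infinite clusters burn.
- Ahlberg, Duminil-Copin, Kozma and Sidoravicius [ADKS] show that high-dimensional percolation recovers quickly from *one* fire. Constructing the critical process for $d\ge3$ is open, see [RSY, §2.1].
- On the complete graph, Crane, Ráth and Yeo [CRY] show that the edges are independent given the ages of the vertices, and find the limiting age distribution. We use both facts.
- For frozen percolation on the complete graph, Ráth, Szőke and Yeo [RSY] show that the distance to criticality is of order $\lambda$ and is mean-reverting. Section 5.1 is a spatial counterpart of this mechanism.

We prove critical power laws for a translation invariant, finite-range forest fire in a fixed dimension. We know of no earlier result of this kind. We do **not** construct the process with $\lambda=0$ at a fixed range: the range must be at least a power of $\log(1/\lambda)$.

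### 1.2 The model

Let $|\cdot|$ be the maximum norm and $J(x,y)=(2L+1)^{-d}\mathbf 1\{|x-y|\le L\}$. The edges of $\Lambda\subseteq\mathbb Z^d$ are the pairs with $0<|x-y|\le L$. All are empty at time $0$. Independent Poisson clocks drive two mechanisms.

**(A)** The clock of the edge $xy$ rings at rate $J(x,y)$ and makes it occupied.

**(B)** Lightning strikes each vertex at rate $\lambda$ and empties all edges of its cluster.

For finite $\Lambda$ this is a Markov chain. For infinite $\Lambda$ our results apply to any process obeying these rules. Let $\mathcal C_t$ be the cluster of the origin at time $t$.

By [RT, Theorem 1], the critical forest fire equations
$$\dot v_k=\frac k2\sum_{l=1}^{k-1}v_lv_{k-l}-kv_k\quad(k\ge2),\qquad \sum_kv_k=1,\qquad v_1(0)=1$$
have a unique solution. For $t\ge1$ it satisfies $\dot v_1=-v_1+\varphi(t)$ and $\sum_{l\ge k}v_l(t)\asymp k^{-1/2}$. The burning rate $\varphi$ is positive and locally Lipschitz.

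### 1.3 The main results

Fix $d\ge7$ and $\bar t>1$. Constants, including those in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $d$ and $\bar t$. Throughout we assume
$$L\ge L_0(d,\bar t),\qquad e^{-L^{1/100}}\le\lambda\le 1/L,\qquad \Lambda\supseteq[-\lambda^{-7},\lambda^{-7}]^d\cap\mathbb Z^d .$$

**Theorem 1.** *For $1+L^{-1/2}\le t\le\bar t$ the following hold.*

1. *$\mathbf P(|\mathcal C_t|\ge k)\asymp k^{-1/2}$ for $1\le k\le c\lambda^{-2}$. For every $k$ this probability is at most $Ck^{-1/2}e^{-c\lambda^2k}+e^{-\sqrt L}$.*
2. *$\mathbf P(x\in\mathcal C_t)\asymp L^{-2}|x|^{2-d}$ for $L^{8/7}\le|x|\le L\lambda^{-1/2}$.*
3. *$\lambda\,\mathbf E(|\mathcal C_t|\wedge\lambda^{-3})=\varphi(t)+O(L^{-1/14})$.*

**Theorem 2.** *For $0\le t\le\bar t$ and every $k$, $\;|\mathbf P(|\mathcal C_t|=k)-v_k(t)|\le C_kL^{-1/3}$.*

Theorem 1 is beyond the reach of a law of large numbers. Mean field approximations have errors polynomial in $1/L$, whereas the system tunes itself with precision $\lambda$, which may be stretched-exponentially small.

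The proof rests on the following picture. Given the past fires, the configuration is an inhomogeneous percolation. Let $V(x)$ measure its local excess density, and let $H=I-J$. The relative excess of the burning rate is about $(H+\lambda)^{-1}V$, so
$$\dot V\approx-(H+\lambda)^{-1}V+\text{errors}.$$
A perturbation of wavelength $RL$ is harmful once its size reaches $R^{-2}$, but it is damped at rate $R^2$. Hence errors of size $L^{-c}$ are harmless on every scale. We pay only for the number of scales.

Section 2 collects tools. Section 3 treats percolation with given ages, and Section 4 computes the effect of the fires. Section 5 proves stability, and Section 6 deduces the theorems.

## 2 Ages and Green functions

Put
$$\varepsilon=L^{-1/7},\qquad \ell=\log(1/\lambda),\qquad \bar a=\bar t+2,\qquad t_1=1+L^{-1/2}.$$
Then $\log L\le\ell\le L^{1/100}$, so $\ell^4\varepsilon=o(\sqrt\varepsilon)$.

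Until Section 6.2 we work on a torus $\mathbb T$ whose side $n\in[\lambda^{-7}/2,\lambda^{-7}]$ is divisible by $\lfloor\sqrt L\rfloor$. We tile it by cubes of side $\lfloor\sqrt L\rfloor$, called *cells*.

We write $\langle x\rangle=1+|x|/L$. The symbol $\|\cdot\|$ is the supremum norm or the corresponding operator norm. The diagonal matrix of a function $f$ is $[f]$. For a matrix $E$, both $E=O(f)$ and $E\lesssim f$ mean $|E(x,y)|\le Cf(x-y)$. In such bounds $I$ is the indicator of $0$.

### 2.1 The mean field solution

We quote the following from [CRY, §§1–2]. There are probability measures $\pi_t$ on $[0,t]$, with $\pi_t=\delta_t$ for $t\le1$. Consider the branching process whose root has type distributed as $\pi_t$, and in which type $a$ has Poisson offspring of intensity $(a\wedge b)\pi_t(db)$. Its total size has law $(v_k(t))_k$.

For $t\ge1$ the operator $\mathcal Lf(a)=\int(a\wedge b)f(b)\,\pi_t(db)$ has an eigenfunction $\theta_t\ge0$ with
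$$\mathcal L\theta_t=\theta_t,\qquad \pi_t(\theta_t)=1,\qquad \pi_t(\theta_t^3)=1/\varphi(t).\tag{2.1}$$
Let $\nu_t$ be the image of $\pi_t$ under $a\mapsto t-a$, and put $\vartheta_t(b)=\theta_t((t-b)_+)$. The age equation of [CRY] reads
$$\dot\nu_t=\varphi(t)(\delta_t-\vartheta_t\nu_t),\qquad t>1.\tag{2.2}$$
Put $\sigma_t=\pi_t(\theta_t^2)$. Note that $\theta_1(a)=a\wedge1$ and $\varphi(1)=1$.

**Lemma 1.** *Uniformly in $t\in[1,\bar t]$:*

(a) *$\theta_t$ is $1$-Lipschitz, $a/\bar a\le\theta_t(a)\le a$ on $[0,\bar a]$, $\sigma_t\asymp1$, and $c\le\varphi(t)\le1$.*

(b) *If $\pi_t(\theta_tf)=0$, then $\|\mathcal L^kf\|\lesssim e^{-ck}\|f\|$.*

(c) *The map $t\mapsto\vartheta_t$ is Lipschitz in the supremum norm and in total variation.*

*Proof.* (a) By (2.1), $\theta$ is concave and increasing, with $\theta(0)=0$, $\theta'\le1$ and $\theta(\bar a)\ge1$. Jensen's inequality gives the rest.

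(b) The Markov kernel $P(a,db)=(a\wedge b)\theta(b)\pi(db)/\theta(a)$ preserves $\theta^2\pi$. It dominates $b\,\theta(b)\pi(db)/\bar a$, which has mass at least $1/\bar a$. Apply Doeblin's theorem to $\mathcal L^kf=\theta P^{k-1}(\mathcal Lf/\theta)$.

(c) In the variable $b$, the operator $\mathcal L$ has kernel $(t-b\vee b')_+\nu_t(db')$. By (2.2) it is Lipschitz in $t$ in operator norm. So it fixes $\vartheta_s$ up to $O(|t-s|)$. Part (b) and the normalization give $\|\vartheta_t-\vartheta_s\|\lesssim|t-s|$. For the variation, use $-\vartheta_t'(b)=\mathbf 1\{b<t\}\int_{[0,b)}\vartheta_t\,d\nu_t$. ∎

### 2.2 The process of ages

For $a\in[0,\bar a]^{\mathbb T}$ put $A(x,y)=J(x,y)(a_x\wedge a_y)$. *Percolation with ages $a$* occupies the edges independently, with probabilities $1-e^{-A(x,y)}$.

A *fire* is the vertex set of a struck cluster. Let $b_x(t)$ be the time of the last fire containing $x$, or $0$ if there is none, and let $a_x(t)=t-b_x(t)$. Let $\mathcal F_t$ be generated by the strikes and the fires up to time $t$.

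**Lemma 2** (cf. [CRY]). *Given $\mathcal F_t$, the configuration is percolation with ages $a(t)$. In particular the fire $F$ has $\mathcal F_t$-intensity $\lambda\sum_y\mathbf P_{a(t-)}(\mathcal C(y)=F)$.*

*Proof.* Condition on the strikes and use induction. Growth between strikes preserves the claim. At a strike, the event that the struck cluster has vertex set $F$ depends only on the edges meeting $F$. These edges are empty afterwards, and the others keep their product law. ∎

### 2.3 Elementary facts about Green functions

Define the envelopes
$$\gamma_m(x)=L^{-d}\langle x\rangle^{2-d}(1+m\langle x\rangle^2)^{-3},\qquad \Gamma_m=\gamma_m+\varepsilon^{-1}(I+\gamma_1).$$
The second term makes short-range matrices, such as $I$ and $J$, of order $\varepsilon\Gamma_m$. Splitting a convolution at distance $|x|/2$ gives, for $f\ge0$,
$$f*\gamma_m(x)\lesssim\gamma_m(x)\sum f+\frac{\langle x\rangle^2}{1+m\langle x\rangle^2}\max_{|y|\ge|x|/2}f(y).\tag{2.3}$$
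Hence $\gamma_m*\gamma_{m'}\lesssim\gamma_m/m'$ for $m\le m'\le1$. For $m\le m'\le2\varepsilon$ it follows that
$$\sum\Gamma_m\lesssim1/m,\qquad\gamma_1*\Gamma_m\lesssim\Gamma_m,\qquad\Gamma_m*\Gamma_{m'}\lesssim\Gamma_m/m'.\tag{2.4}$$
Since $d>6$, we also have $\gamma_0*\gamma_0\lesssim L^{-d}\langle x\rangle^{4-d}$ and $\gamma_0*\gamma_0*\gamma_0\lesssim L^{-d}$.

On $\mathbb Z^d$ we use the standard bounds
$$J^k(x)+\sqrt k\,|J^k(x+y)-J^k(x)|\lesssim L^{-d}k^{-d/2}e^{-c\langle x\rangle^2/k}\qquad(k\ge1,\ |y|\le L).\tag{2.5}$$
They follow, uniformly in $L$, by Fourier inversion in each coordinate with a shifted contour.

Let $\sigma\asymp1$, $\lambda\le m\le2\varepsilon$, and
$$G=(\sigma H+m)^{-1}=\sum_{k\ge0}\sigma^k(\sigma+m)^{-k-1}J^k.$$
Sum (2.5) over $k$ and over the periods of the torus. With $\zeta=I+L^{-d}\langle x\rangle^{1-d}e^{-c\sqrt m\langle x\rangle}$ we get
$$G\lesssim I+\gamma_m,\qquad|G(x)-G(y)|\lesssim\langle x-y\rangle(\zeta(x)+\zeta(y)),\qquad\zeta*\zeta\lesssim I+\gamma_m.\tag{2.6}$$
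For the middle bound, telescope if $|x-y|\le|x|/2$, and otherwise use $G\lesssim\langle\cdot\rangle\zeta$.

**Lemma 3.** *Let $\lambda\le m\le m'\le2\varepsilon$.*

(a) *For every function $V$, $\;G[V]G=O(\|GV\|\,\Gamma_m)$.*

(b) *If $S=O(\Gamma_{m'})$ is symmetric and $\Phi=I+(m'-m)G$, then $\Phi S\Phi=m'^2G[S\mathbf 1]G+O(\Gamma_m)$.*

*Proof.* Put
$$B_S(x,y)=\sum_{u,v}S(u,v)\,(G(x,u)-G(x,v))\,(G(y,u)-G(y,v)).$$

(a) Let $w=GV$. Write $V=(\sigma H+m)w$ and move the operator onto $G(x,\cdot)G(\cdot,y)$. The product rule gives
$$G[V]G=G[w]+[w]G-mG[w]G-\sigma B_{[w]J}.$$
Now apply (2.4) and (2.6).

(b) We first show $B_S\lesssim\Gamma_m/m'^2$. By (2.6), the pairs with $\langle u-v\rangle^2\le1/m$ contribute at most a constant times
$$\Big(\sum f\Big)\zeta*\zeta+f*\zeta*\zeta,\qquad f=\langle x\rangle^2\Gamma_{m'}\mathbf 1\{\langle x\rangle^2\le1/m\}.$$
Here $\sum f\lesssim m'^{-2}$ and $f\lesssim m'^{-2}(I+\langle x\rangle^{-2}\gamma_m)$, so (2.3) gives the bound. On the remaining pairs $S\lesssim(m/m')^3\gamma_m$. There we bound differences of $G$ by sums and get $(m/m')^3\Gamma_m/m^2$, which also suffices.

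By symmetry, $GSG=G[S\mathbf 1]G-\frac12B_S$. By (2.4), the terms $S$, $m'GS$, $m'SG$ and $mm'G[S\mathbf 1]G$ are all $O(\Gamma_m)$. ∎

### 2.4 A linear equation

**Lemma 4.** *Let $0<r_0\le\frac12$, and let $b(s)\ge0$ and $r(s)\ge r_0$ be bounded and measurable. Put $\mathcal A(s)=b(s)(H+r(s))^{-1}$ and $U(t,s)=\exp(-\int_s^t\mathcal A)$. Then*
$$\|U(t,s)\|\lesssim\log(1/r_0),\qquad\int_0^t\|U(t,s)\mathcal A(s)\|\,ds\lesssim\log(1/r_0).$$
*If $r\equiv r_0$, then $\|U(t,s)\|\lesssim1$.*

*Proof.* The operator $H$ is an average of products of two difference operators of step at most $L$. So (2.5) gives $\|HJ^k\|\lesssim1/(k+1)$, whence $\|He^{-sH}\|\lesssim1/s$. By the standard characterization of bounded analytic semigroups [P, §2.5], there is $\omega\in(\pi/4,\pi/2)$, independent of $L$ and $n$, such that $\|(z-H)^{-1}\|\lesssim1/|z|$ for $|\arg z|\ge\omega$.

Use Cauchy's formula on the boundary of $\{|z|\le r_0/2\}\cup\{|z|\le3,\ |\arg z|\le\omega\}$. On this contour $\oint|dz|/|z|\lesssim\log(1/r_0)$. Also $\alpha_s=b(s)/(z+r(s))$ satisfies $\operatorname{Re}\alpha_s\ge c|\alpha_s|$. Thus $|e^{-\int_s^t\alpha}|\le1$ and $\int_0^t|\alpha_se^{-\int_s^t\alpha}|\,ds\lesssim1$, which proves the first two bounds.

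For the last, put $p=\int_s^tb$ and $z'=z+r_0$. On the contour $|z'|\asymp|z|$, and
$$\Big|e^{-p/z'}-\frac{z'}{z'+p}\Big|\lesssim\min\Big(\frac{|z|}p,\frac p{|z|}\Big).$$
This has bounded integral against $|dz|/|z|$. Finally, $\|(H+r_0)(H+r_0+p)^{-1}\|\le2$. ∎

## 3 Percolation with given ages

### 3.1 Correlation inequalities

For percolation with ages $a$, write
$$T(x,y)=\mathbf P(x\leftrightarrow y),\quad\chi=T\mathbf 1,\quad K=JTJ,\quad\kappa=J\chi,\quad\Pi(x,y)=T(x,y)\,(TJT)(x,y).$$
The following are classical consequences of the BK inequality, see [AN].

First, if $g\ge0$ and $(Tg)^2\le\beta g$ pointwise, the tree-graph inequality gives
$$\mathbf E\Big(\sum_{z\in\mathcal C(y)}g(z)\Big)^k\le(2k-3)!!\,\beta^{k-1}(Tg)(y).\tag{3.1}$$
With $g=\mathbf 1$ this yields
$$\mathbf E|\mathcal C(y)|^2\le\|\chi\|^3,\qquad\mathbf P(|\mathcal C(y)|\ge k)\le2\|\chi\|k^{-1}e^{-k/(4\|\chi\|^2)}.\tag{3.2}$$

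Second, condition on $\mathcal C(u)=S$. Deleting $S$ lowers $T(v,y)$ by at most $\sum_{z\in S}T(v,z)T(z,y)$. Therefore
$$0\le T(x,u)T(v,y)-\mathbf P(x\leftrightarrow u\not\leftrightarrow v\leftrightarrow y)\le\sum_{w,z}T(x,w)T(w,u)T(w,z)T(v,z)T(z,y).\tag{3.3}$$

Third,
$$0\le I+AT-T\le\bar a\,\Pi T.\tag{3.4}$$
The first inequality follows by fixing the first edge of a path. For the second, at most one occupied edge at $x$ is pivotal for $x\leftrightarrow y$. So $(T-I)(x,y)\ge\sum_vA(x,v)\mathbf P(x\not\leftrightarrow v\leftrightarrow y)$, and we condition on $\mathcal C(x)$.

Finally, if $T'$ belongs to ages $a'$ with $a\le a'\le a+\eta$, then fixing the first added edge of a path gives
$$T'\le T+\eta\,TJT'.\tag{3.5}$$

We say that *the triangle is small at mass $m$* if
$$\Pi\lesssim L^{-2}(I+\langle x\rangle^{-3}\gamma_m).$$
Then $\|\Pi\|\lesssim L^{-2}$, and $\Pi\Gamma_m\lesssim L^{-1}\Gamma_m$ by (2.3). The triangle is small whenever $T\lesssim\Gamma_m$, because then $T\lesssim\varepsilon^{-1}(I+\gamma_m)$ and $TJT\lesssim\varepsilon^{-2}L^{-d}\langle x\rangle^{4-d}$.

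### 3.2 Averaging out the ages

Fix $t\in[1,\bar t]$ and drop it from $\pi,\theta,\sigma$. Let $D\ge L^{-1/2}$. We call the ages *$D$-regular* if their empirical law in every cell is within $O(D)$ of $\pi$ in Wasserstein distance.

A box $B$ with sides at most $2L+1$ is a union of cells, up to $O(L^{d-1/2})$ points. So for regular ages,
$$\sum_{y\in B}\big(g(a_y)-\pi(g)\big)=O\big(DL^d(\|g\|+\operatorname{Lip}g)\big).\tag{3.6}$$
The support of $y\mapsto J(x,y)J(y,z)$ is such a box. Hence $J[g(a)]J=\pi(g)J^2+O(D\gamma_1)$ for bounded Lipschitz $g$.

Put $\Theta=[\theta(a)]$ and $A^\alpha(x,y)=J(x,y)(\alpha\wedge a_y)$.

**Lemma 5.** *Let $m\le2\varepsilon$. Suppose that the ages are $D$-regular, $T\le N\Gamma_m$, and the triangle is small at mass $m$. Then, up to errors $O(\gamma_1+ND\Gamma_m)$ uniform in $\alpha\in[0,\bar a]$,*
$$A^\alpha T=\theta(\alpha)JT,\qquad T=I+\Theta JT,\qquad J\Theta T=\sigma JT,\qquad J^2T=JT.$$

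*Proof.* Write $\approx$ for equality up to the stated error, and put $h(\alpha)=A^\alpha T$. By (3.4) and (3.6),
$$h(\alpha)\approx A^\alpha AT\approx\int(\alpha\wedge\beta)\,Jh(\beta)\,\pi(d\beta).$$
That is, $h\approx\mathcal LJh$, where $\mathcal L$ acts on the variable $\alpha$.

Let $X=\sigma^{-1}\int\theta h\,d\pi=\sigma^{-1}J\Theta T$. Integrating against $\theta\pi$ gives $X\approx JX$. The remainder $h-\theta X$ is orthogonal to $\theta$, and $(I-\mathcal LJ)(h-\theta X)\approx0$. We invert by the Neumann series, using Lemma 1(b) and $\sum_ke^{-ck}J^k\lesssim I+\gamma_1$. This gives $h\approx\theta X$.

Row $x$ of $AT$ is row $x$ of $h(a_x)$, so $T\approx I+\Theta X$. Since $\pi(\theta)=1$, we get $JT\approx J\Theta X\approx JX\approx X$. All four claims follow. ∎

### 3.3 The Riccati equation

The differential inequalities behind the next proposition are those of [AN]. Duminil-Copin, Markar, Panis and Slade [DMPS] use them in place of the lace expansion to bound the homogeneous two-point function. We need asymptotics without translation invariance.

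Fix $L^{-1/3}$-regular ages $\hat a$ and a number $\mu\in[\lambda,L^{-1/3}]$. A subscript $\eta$ refers to percolation with ages $(\hat a-\eta)_+$. Put
$$m_\eta=\mu+\eta,\qquad G_\eta=(\sigma H+m_\eta)^{-1},\qquad w_\eta=m_\eta\kappa_\eta-1.$$

**Proposition 1.** *We have $\|\chi_\eta\|\lesssim1/\eta$ for $\varepsilon\le\eta\le3$. Suppose in addition that $\|w_\eta\|\le\sqrt\varepsilon$ for all $\eta\in[0,\varepsilon]$. Then there is a function $V$ such that, for these $\eta$ and with $m=m_\eta$,*
$$T_\eta\lesssim\Gamma_m,\qquad K_\eta=G_\eta+O(\sqrt\varepsilon\,\Gamma_m),\tag{3.7}$$
$$-\partial_\eta K_\eta=K_\eta^2+O(\varepsilon\Gamma_m/m),\tag{3.8}$$
$$w_\eta=G_\eta V+O(\ell\varepsilon),\qquad w_\varepsilon=O(\varepsilon).\tag{3.9}$$

*Proof. Step 1: $\eta\ge\varepsilon$.* Apply (3.6) to $g(b)=(\hat a_x\wedge b)\theta(b)$, whose norm is $O(\theta(\hat a_x))$. This gives $A_0\theta(\hat a)\le(1+CL^{-1/3})\theta(\hat a)$. Moreover $A_\eta\le(1-\eta/\bar a)A_0$ and $A_\eta(x,y)\lesssim\theta(\hat a_x)J(x,y)$. Hence, for $k\ge1$,
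$$\|A_\eta^k\|\lesssim e^{-c\eta k},\qquad A_\eta^k(x,y)\lesssim L^{-d}e^{-c\eta k}.$$
As $T_\eta\le\sum_kA_\eta^k$, the bound on $\chi_\eta$ follows.

We also get $T_\varepsilon\lesssim I+L^{-d}\varepsilon^{-1}e^{-c\varepsilon\langle x\rangle}$ and $T_\varepsilon JT_\varepsilon\lesssim L^{-d}\varepsilon^{-2}$. Now $e^{-c\varepsilon\langle x\rangle}\lesssim(\varepsilon\langle x\rangle)^{-d-7}$ and $L^{-d}\varepsilon^{-d-10}\le L^{-2}$. So the triangle is small at $\eta=\varepsilon$.

*Step 2: the initial condition.* Let $\eta=\varepsilon$ and $\Gamma=\Gamma_{m_\varepsilon}$. Let $N\ge1$ be minimal with $T\le N\Gamma$. Put $\hat\Theta=[\theta(\hat a)]$ and $X=J\hat\Theta T$. The shifted ages are $\varepsilon$-regular. So by Lemma 5, both $JT$ and $J\hat\Theta JT$ equal $X/\sigma+O(N\varepsilon\Gamma)$.

With $Y=[\mathbf 1\{\hat a<\varepsilon\}]$ we have
$$0\le A_\varepsilon-A_0+\varepsilon J\le\varepsilon(YJ+JY).$$
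Here $\hat\Theta Y\le\varepsilon I$, and $YT=Y$ because vertices of age $0$ are isolated. By (3.6), $J\hat\Theta A_0=J^2\hat\Theta+O(L^{-1/3}\gamma_1)$. Multiply (3.4) by $J\hat\Theta$ and use $\mu\le L^{-1/3}\le\varepsilon^2$:
$$(\sigma H+m_\varepsilon)X/\sigma=J\hat\Theta+O(N\varepsilon^2\Gamma).$$
Thus $JT=G_\varepsilon J\hat\Theta+O(N\varepsilon\Gamma)$. Since $T\le I+\bar aJT$, we get $N\lesssim1+N\varepsilon$, so $N\lesssim1$.

Multiply by $J$ on the right, and note that $\sigma HG=I-mG=O(\varepsilon\Gamma)$. This gives
$$K_\varepsilon=G_\varepsilon+O(\varepsilon\Gamma),$$
and hence $w_\varepsilon=O(\varepsilon)$.

*Step 3: the equation.* Put $E_\eta=K_\eta-G_\eta$. Let $\eta_*\ge0$ be minimal such that $|E_\eta|\le\ell\sqrt\varepsilon\,\Gamma_{m_\eta}$ on $[\eta_*,\varepsilon]$. On this interval $T\le I+\bar aJ+\bar a^2K\lesssim\Gamma_m$, so the triangle is small.

Russo's formula and (3.3) give
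$$|\partial_\eta T+TJT|\le T\Pi T+JT+TJ,$$
where the last two terms account for vertices of age $0$. By Lemma 5 and transposition, $JT=K\Theta+O(\varepsilon\Gamma_m)$. Also $K\Theta K=JT(J\Theta J)TJ=K^2+O(\varepsilon\Gamma_m/m)$. Therefore $J(TJT)J=K^2+O(\varepsilon\Gamma_m/m)$. This proves (3.8) on $[\eta_*,\varepsilon]$.

*Step 4: solving it.* We have
$$-\partial_\eta E=GE+EG+R,$$
where $R_\eta=O(r\Gamma_m/m)$ is symmetric and $r=\ell^2\varepsilon$. With $\Phi_s=G_\eta G_s^{-1}=I+(s-\eta)G_\eta$, Duhamel's formula reads
$$E_\eta=\Phi_\varepsilon E_\varepsilon\Phi_\varepsilon+\int_\eta^\varepsilon\Phi_sR_s\Phi_s\,ds.$$
Define $V=m_\varepsilon^2E_\varepsilon\mathbf 1+\int_{\eta_*}^\varepsilon m_s^2R_s\mathbf 1\,ds$. The part of this integral over $[\eta_*,\eta]$ is $O(rm_\eta)$. Lemma 3(b) and $\int ds/m_s\lesssim\ell$ give the first formula below. Applying it to $\mathbf 1$ gives the second:
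$$E_\eta=G_\eta[V]G_\eta+O(\ell r\Gamma_m),\qquad w_\eta=G_\eta V+O(\ell r).$$
By the hypothesis on $w_\eta$, we get $\|G_\eta V\|\lesssim\sqrt\varepsilon$. Lemma 3(a) then gives $E_\eta=O(\sqrt\varepsilon\,\Gamma_m)$. Since $\ell$ is large, continuity forces $\eta_*=0$. We may now repeat this step with $r=\varepsilon$, which gives (3.9). ∎

**Lemma 6.** *Let $\chi(s)$ be the mean cluster size when all ages equal $s$. There is $t_\lambda=1+O(1/L)$ such that $1/\chi(t_\lambda-\eta)=\lambda+\eta(1+O(1/L))$ for $0\le\eta\le t_\lambda$.*

*Proof.* Let $t_\lambda$ be the largest $s$ with $\chi(s)\le1/\lambda$ and $\|\Pi\|\le1/L$. The bounds $\chi(s)\le1/(1-s)$ and $\|\Pi\|\le L^{-d}\chi^3$ show that $t_\lambda\ge1-L^{-1/2}$. By Russo's formula and (3.3), $(1/\chi)'=-1+O(1/L)$ on $[0,t_\lambda]$.

So Proposition 1 applies with $\pi=\delta_1$, $\hat a\equiv t_\lambda$ and $\mu=1/\chi(t_\lambda)$. It gives $\|\Pi\|\lesssim L^{-2}$. By maximality, $\chi(t_\lambda)=1/\lambda$, and the claims follow. ∎

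## 4 The effect of the fires

### 4.1 Shifted ages

To treat the times before and after gelation together, we add a deterministic shift $\xi(t)$ to all ages. From now on $\pi,\theta,\sigma,\varphi$ are taken at time $t\vee1$. Define
$$\mu=\frac\lambda\varphi,\qquad q=\frac\lambda{\mu+\xi},\qquad\rho=\frac{q\,(1-\xi^2)_+}\varphi,\qquad\dot\xi=\rho-1,\qquad\xi(0)=t_\lambda.$$
Here $q$ is the predicted burning rate, and $\rho$ is the speed at which the shifted ages grow.

We have $\xi>0$ and $-1\le\dot\xi\le-\xi/(C\lambda+\xi)$. Integrating, and using $\lambda\ell\le L^{-1}\log L$, we find
$$\xi=(1-t)_++O(L^{-1/2}),\quad\xi(t_1)\le\lambda^2,\quad\int_{\{\xi>\lambda\}}q\,dt\lesssim\lambda\ell,\quad\int_0^{t_1}q\,dt\lesssim L^{-1/2}.\tag{4.1}$$

We use the notation of Section 3.3 with $\hat a=a(t)+\xi(t)$. The true configuration corresponds to $\eta=\xi$. By Lemma 2, a vertex $z$ burns with intensity $\psi(z)=\lambda\chi_\xi(z)$.

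For a cell $Q$, let $\nu_t^Q$ be the empirical law of $(b_x(t))_{x\in Q}$. Put
$$D_t=L^{-1/2}\vee\max_Q\sup_r\big|(\nu_t^Q-\nu_t)[0,r]\big|,$$
$$\tau=\inf\Big\{t:\ D_t>L^{-1/3}\ \text{ or }\ \max_{\eta\le\varepsilon}\|w_\eta(t)\|>\sqrt\varepsilon\Big\}.$$
By Lemma 6, $w_\eta(0)=O(1/L)$. For $t<\tau$, Proposition 1 applies by (4.1). In particular $\psi\lesssim q$.

Put $u=w_\xi\mathbf 1\{\xi\le\varepsilon\}$. We claim that for $t<\tau$,
$$\psi(z)=q\,\theta(\hat a_z)(1+u(z))+O(\varepsilon q),\tag{4.2}$$
except on a set of density at most $L^{-1/3}$ in each cell. For $\xi\le\varepsilon$ this is Lemma 5.

For $\xi>\varepsilon$ we have $1-t\gtrsim\varepsilon$ and $\chi_\xi\le1/(1-t)$. We discard the vertices that have already burnt. By (3.4), the minimum $\chi_*$ of $\chi_\xi$ over the others satisfies $\chi_*\ge1-O(\varepsilon)+t(1-O(\varepsilon^2))\chi_*$. So $\chi_*\ge(1-O(\varepsilon))/(1-t)$, and (4.2) follows from (4.1).

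### 4.2 The drift

**Lemma 7.** *For $t<\tau$ and $\eta\le\varepsilon$,*
$$dw_\eta=-\rho\,G_\eta u\,dt+O(\varepsilon q/m_\eta)\,dt+dM_\eta,$$
*where $M_\eta$ is the compensated sum of the jumps of $w_\eta$.*

*Proof.* We drop the subscript $\eta$. By (3.8), between fires
$$\dot\kappa=\rho K\kappa+O(\varepsilon q/m^2).\tag{4.3}$$
A fire $F$ resets the ages of its vertices to $(\xi-\eta)_+$. In the monotone coupling this deletes some edges meeting $F$. The deleted set is the union of the sets deleted by resetting each $z\in F$ alone.

*Step 1: the vertices of a fire act additively.* Fix $x,y$. Let $i(F)$ indicate that resetting $F$ destroys the connection $x\leftrightarrow y$. Call $z\ne z'$ *in series* if some simple occupied path from $x$ to $y$ visits both. Call them *in parallel* if, for some $v,v'$, there are edge-disjoint connections
$$x\leftrightarrow v,\qquad v\leftrightarrow z\leftrightarrow v',\qquad v\leftrightarrow z'\leftrightarrow v',\qquad v'\leftrightarrow y.$$
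We claim that $|i(F)-\sum_{z\in F}i(\{z\})|$ is at most the number of such pairs in $F$.

If $i(\{z\})=1$, then every path visits $z$. This proves the claim when the sum is positive. Suppose that the sum is $0$, that $i(F)=1$, and that no pair in $F$ is in series. Take a simple path. It meets $F$ in exactly one vertex $z$. A simple path that survives the reset of $z$ meets $F$ in exactly one vertex $z'\ne z$. Its excursion from the first path through $z'$ must bypass $z$, since otherwise $z,z'$ are in series. So they are in parallel, which proves the claim.

By the tree-graph inequality, fires containing $z$ and $z'$ have intensity at most
$$Cq\,T_0^2(z,z')\lesssim q\varepsilon^{-2}L^{-d}\langle z-z'\rangle^{4-d}.$$
Apply BK and sum over $y$. The error in the drift of $\chi(x)$ is at most $Cq/m^2$ times
$$\max_z\sum_{z'\ne z}T_0(z,z')\,T_0^2(z,z')+\max_v\sum_{z,z'}T_0(v,z)T_0(v,z')\big(T_0^2(z,z')\big)^2.$$
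As $d>6$, this is $O(\varepsilon^{-6}L^{-d})$, hence $O(\varepsilon)$.

*Step 2: one vertex.* Let $\chi^{z,\alpha}$ denote $\chi$ after the age of $z$ is lowered to $\alpha$, which may depend on $z$. We claim
$$\sum_z\big|\chi^{z,\alpha}(x)-\chi^{z,0}(x)-(A^\alpha T)(z,x)\,(A^\alpha\chi)(z)\big|\lesssim\varepsilon/m^2.\tag{4.4}$$
Write $\chi(x)=\sum_yT(x,y)$. The terms with $z\in\{x,y\}$ contribute $O(1/m)$, which is $O(\varepsilon/m^2)$. For the others, the difference of the connection probabilities is
$$\mathbf E^\circ\big[(1-e^{-p_x})(1-e^{-p_y});\ x\not\leftrightarrow y\big],\qquad p_x=\sum_{v\in\mathcal C(x)}A^\alpha(z,v),$$
where $\circ$ means that $z$ is deleted. We make three replacements. Each costs $O(L^{-2}/m^2)$ after summing over $y$ and $z$.

- Replace the product by $p_xp_y$. By conditioning on $\mathcal C(x)$, this costs at most $\mathbf Ep_x^2\,\mathbf Ep_y+\mathbf Ep_x\,\mathbf Ep_y^2$. Here $\mathbf Ep_x^2\lesssim\sum_vT(x,v)\,((TJ)(v,z))^2$, and the squared entries of $TJ$ have row and column sums $O(L^{-2})$.
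- Expand $p_xp_y$ and factorize by (3.3). The error is $T\Pi T$, with $J^2$ in place of $J$ in the definition of $\Pi$.
- Replace $T^\circ$ by $T$. Use $T(x,v)-T^\circ(x,v)\le T(x,z)T(z,v)$ and $(JT)(z,z)\lesssim L^{-2}$.

This proves (4.4).

*Step 3: cancellation.* Use (4.4) with the ages of $z$ before and after the reset. Apply $J$ in the variable $x$, and use Lemma 5. Up to $O(\varepsilon q/m^2)$, the fires give $\kappa(x)$ the drift
$$-\sum_zK(x,z)\kappa(z)\,\psi(z)\big(\theta(\hat a_z)^2-\theta(\xi)^2\big).$$
Insert (4.2). Each of $K(x,z)$, $\kappa(z)$ and $1+u(z)$ depends on $z$ through a factor $J(z,\cdot)$. So (3.6) lets us average the function of $\hat a_z$. By (2.1) and (4.1), its mean is
$$\pi(\theta^3)-\theta(\xi)^2=(1-\xi^2)_+/\varphi+O(\varepsilon).$$
The drift from fires is therefore $-\rho K(\kappa(1+u))+O(\varepsilon q/m^2)$.

Adding (4.3) leaves $-\rho K(\kappa u)$. By (3.7), and since $u$ and $m\kappa-1$ are $O(\sqrt\varepsilon)$, this equals $-\rho\,Gu/m+O(\varepsilon q/m^2)$. Finally, $\dot m=0$ for $t<1$, and $|\dot m|\lesssim\lambda\lesssim\varepsilon q$ for $t>1$. ∎

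### 4.3 The fluctuations

Let $\mathcal H=\{0\}\cup\{2^j\lambda\le\varepsilon:j\ge0\}$. For $\eta\in\mathcal H$, cut $[0,\bar t]$ into *windows* on which $\int q\,dt=\lambda+\eta$; the last may be shorter. Let $M^Q$ be the martingale part of $\nu^Q$. All martingales are stopped at $\tau$.

**Lemma 8.** *With probability at least $1-e^{-L/2}$, the following are all $O(L^{-1/2})$:*

- *the oscillation of $M_\eta(x)$ on each window, for all $x$ and all $\eta\in\mathcal H$;*
- *$M_t^Q[0,r]$, for all $Q,t,r$;*
- *all jumps of $D_t$ and of $w_\eta$, $0\le\eta\le\varepsilon$, up to and including time $\tau\wedge\bar t$.*

*Proof.* Consider a compensated sum whose jump at a fire $F$ is at most $\sum_{z\in F}g(z)$ in absolute value. Suppose that $(T_0g)^2\lesssim L^{-3}g$, and that $(\sum g)\int q\,dt\lesssim1/\varepsilon$ on the time interval considered. By Lemma 2 and (3.1), the compensator of the $k$-th absolute powers of the jumps is at most $C\varepsilon^{-1}k!\,(CL^{-3})^{k-1}$.

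Bernstein's inequality [G] says that bounds $\frac12k!\,\beta^{k-2}B$ for all $k\ge2$ imply $\mathbf P(\sup|M|\ge a)\le2e^{-a^2/(2a\beta+2B)}$. So our martingale stays below $L^{-1/2}$ with probability at least $1-e^{-L}$. Applied to the jumps $\sum_Fg$ themselves, this also bounds $\sum_Fg$ for every fire.

Let $g_m=\gamma_0(1+m\langle x\rangle^2)^{-2}$. Then $\sum g_m\lesssim1/m$. By (2.3) and the bound on $\gamma_0*\gamma_0$,
$$(I+\gamma_0)*g_m\lesssim L^{-d}\langle x\rangle^{4-d}(1+m\langle x\rangle^2)^{-1}.$$
The square of the right side is at most $L^{-d}g_m$.

By BK, the jump of $w_\eta(x)$ is at most $m\sum_{z\in F}(JT_\eta)(x,z)\chi_\eta(z)$. So we can take $g=C\varepsilon^{-1}g_{\lambda+\eta}(\cdot-x)$. This $g$ also bounds the jumps for all larger $\eta$.

For $M^Q[0,r]$ take $g=\mathbf 1_Q/|Q|+g_1(\cdot-x_Q)$ with $x_Q\in Q$. Then $(T_0g)^2\lesssim\varepsilon^{-2}L^{-d/2}g$.

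Take a union bound over the $\lambda^{-C}$ choices, with $r$ restricted to $L^{-1/2}\mathbb Z$. The fraction of $Q$ burnt between consecutive grid times is then $O(L^{-1/2})$. This extends the bound on $M^Q$ to all $r$. ∎

## 5 Stability

**Proposition 2.** *On the event of Lemma 8, $\tau>\bar t$.*

We show that on this event, for $t<\tau$ with $t\le\bar t$,
$$\max_{\eta\le\varepsilon}\|w_\eta\|\lesssim\ell^4\varepsilon,\qquad D_t\lesssim L^{-1/2}\log L.\tag{5.1}$$
Both bounds are far below the thresholds defining $\tau$, and so are the jumps at $\tau$. The proposition then follows by right-continuity.

### 5.1 Bounds on $w$

Fix $\eta\in\mathcal H$, and note that $m_\eta\asymp\bar m:=\lambda+\eta$. Put $\mathcal A=\rho\mathbf 1\{\xi\le\varepsilon\}G_\xi$. The Green functions commute, so (3.9) gives, for $\xi\le\varepsilon$,
$$G_\eta w_\xi=G_\xi\big(w_\eta+O(\ell\varepsilon)\big)+O(\ell\varepsilon/\bar m).$$
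Interpolate $M_\eta$ linearly in the clock $\int q$ on each full window, and keep the interpolation constant on the last window. The interpolation has derivative $O(\varepsilon q/\bar m)$ and is within $O(\varepsilon)$ of $M_\eta$.

Lemma 7 therefore gives an absolutely continuous $z=w_\eta+O(\varepsilon)$ with
$$\dot z=-\mathcal A(z+g)+f,\qquad\|g\|\lesssim\ell\varepsilon,\qquad\|f\|\lesssim\ell\varepsilon q/\bar m.$$
Apply the bounded operator $\bar mG_\eta(t)$ to Duhamel's formula. By Lemma 4,
$$\|\bar mG_\eta(t)z(t)\|\lesssim\ell^2\varepsilon+\ell\varepsilon\int_0^tq(s)\|U(t,s)G_\eta(t)\|\,ds.$$

By (4.1), the times with $\xi(s)>\lambda$ contribute $O(\ell^2)$ to the integral. At the other times $\rho\asymp q\asymp1$ and $\|G_\eta(t)G_\xi(s)^{-1}\|\lesssim1$. There the integrand is $O(\|U(t,s)\mathcal A(s)\|)$, and the contribution is $O(\ell)$.

By (3.9) we conclude that $\|G_\eta^2V\|\lesssim\ell^3\varepsilon/m_\eta$. This extends from $\mathcal H$ to all $\eta\le\varepsilon$, since $G_\eta G_{\eta'}^{-1}$ is bounded when the masses are comparable. Finally,
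$$G_\eta V=G_\varepsilon V+\int_\eta^\varepsilon G_s^2V\,ds=O(\ell^4\varepsilon).$$
Together with (3.9), this is the first bound in (5.1).

### 5.2 Bounds on $D$

For $t\le t_1$, (4.1) and Lemma 8 give $D_t\lesssim L^{-1/2}$. Let $t\ge t_1$, so that $\xi\le\lambda^2$.

Let $P$ denote averaging over cells, and put $\Theta=[\theta(a(t))]$ and $v=\sigma^{-1}P\Theta\psi-\varphi$. We have $\|J-PJ\|+\|J-JP\|\lesssim L^{-1/2}$. Lemma 5 for the true ages gives $\psi=\Theta J\psi+O(D_t)$. Also $J\psi=\varphi+O(\sqrt\varepsilon)$, because $t<\tau$. Hence
$$\psi=\theta(a)(\varphi+v)+O(D_t),\qquad v=O(\sqrt\varepsilon).\tag{5.2}$$

Put $\Delta^Q=\nu^Q-\nu-M^Q$. By (2.2) and (5.2), uniformly on the intervals $[0,r]$,
$$\dot\Delta^Q=v\,(\delta_t-\vartheta_t\nu_t)+O(D_t).\tag{5.3}$$
For $x\in Q$ let $W(x)=\int\vartheta_t^2\,d\Delta^Q$. By (2.1) and Lemma 1(c),
$$\dot W=-v/\varphi+O(D_t).\tag{5.4}$$

Next we express $v$ through $W$. By (3.4), $\psi=A\psi+O(1/L)$. Multiply by $\theta(a)$ and average over the cell $Q$ containing $x$. Let $\pi^Q$ be the empirical law of the ages in $Q$, and let $f_x(\alpha)=(A^\alpha\psi)(x)$. Then
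$$(P\Theta\psi)(x)=(J\Theta\psi)(x)+\int\theta f_x\,d(\pi^Q-\pi)+O(L^{-1/2}).$$
By (5.2),
$$f_x'(\alpha)=\sum_yJ(x,y)\mathbf 1\{a_y>\alpha\}\psi(y)=\varphi\,\theta'(\alpha)+O(\sqrt\varepsilon).$$
So the integral equals $\varphi W+O(\sqrt\varepsilon D_t+L^{-1/2})$. Adding the negligible term $\sigma L^{-1/2}v$, we obtain
$$\sigma(H+L^{-1/2})v=\varphi\,(W+g),\qquad\|g\|\lesssim\sqrt\varepsilon D_t+L^{-1/2}.$$

Insert this into (5.4) and apply Lemma 4 with $r\equiv L^{-1/2}$. With $D_t^*=\sup_{s\le t}D_s$ we get
$$\|W(t)\|\lesssim(L^{-1/2}+\sqrt\varepsilon D_t^*)\log L+\int_{t_1}^tD_s\,ds.$$
It matters here that no logarithm multiplies the integral.

In (5.3), substitute $v=-\varphi\dot W+O(D_t)$ and integrate by parts. The function $s\mapsto\varphi(s)(\delta_s-\vartheta_s\nu_s)[0,r]$ has bounded variation, uniformly in $r$. Hence
$$D_t^*\lesssim(L^{-1/2}+\sqrt\varepsilon D_t^*)\log L+\int_{t_1}^tD_s^*\,ds.$$
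Since $\sqrt\varepsilon\log L\to0$, Grönwall's inequality gives the second bound in (5.1). This proves Proposition 2. ∎

## 6 The critical state

### 6.1 The theorems on the torus

The event $\{\tau>t\}$ belongs to $\mathcal F_t$ and has probability at least $1-e^{-L/2}$. The error is smaller than every power of $\lambda$. By Lemma 2 and translation invariance, it suffices to study percolation with ages $a(t)$ on this event, seen from a uniformly chosen vertex. Let $\mathcal C$ be its cluster. A bar denotes the spatial average.

*Proof of Theorem 2.* Up to $O_k(L^{-d})$, the probability that $|\mathcal C(x_1)|=k$ is
$$\frac1{(k-1)!}\sum_{x_2,\dots,x_k}\ \sum_{\text{trees on }\{1,\dots,k\}}\ \prod_{\text{edges }ij}A(x_i,x_j)\prod_ie^{-(A\mathbf 1)(x_i)}.$$
Use (3.6), with $\pi_t$, to evaluate $A\mathbf 1$ and to sum out the leaves one at a time. Then average over $x_1$. Up to $O_k(L^{-1/3})$, the result is the same expression for the branching process of Section 2.1, which is $v_k(t)$. ∎

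*Proof of Theorem 1.* Let $t\ge t_1$. Then $\lambda\bar\chi=\varphi+O(\sqrt\varepsilon)$ and $\|\chi\|\lesssim1/\lambda$. With (3.2), this proves part 3.

By Lemma 5 and (3.7), for $\langle x-y\rangle\ge1/\varepsilon$,
$$T(x,y)=\theta(a_x)\theta(a_y)G_\xi(x,y)+O(\sqrt\varepsilon\,\gamma_0(x-y)).$$
By the local central limit theorem, $G_\xi\asymp\gamma_0$ in the range of part 2. By (2.2) and $\varphi\le1$, at most a third of the vertices have age below $1/4$. Averaging over translations proves part 2.

For the upper bound in part 1, let $\chi^\beta$ belong to the ages $\beta a$, $0\le\beta\le1$. Russo's formula, (3.3), and the bounds $A\chi^\beta\ge\chi^\beta-1$ and $\|\Pi\|\lesssim L^{-2}$ give
$$\partial_\beta\bar\chi^\beta\ge\tfrac12(\bar\chi^\beta)^2-\bar\chi^\beta.$$
Hence $\bar\chi^\beta\le4/(1-\beta)$.

We now use the relative entropy method of Dewan and Muirhead [DM] and Hutchcroft [H]. Explore $\mathcal C$ edge by edge. Each edge $xy$ contributes $O((1-\beta)^2J(x,y))$ to the relative entropy of the exploration under $\mathbf P_\beta$ with respect to $\mathbf P_1$. The total is $O((1-\beta)^2\bar\chi^\beta)$. Relative entropy dominates the squared Hellinger distance, so
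$$\mathbf P_1(|\mathcal C|\ge k)\le2\bar\chi^\beta/k+C(1-\beta)^2\bar\chi^\beta.$$
Taking $1-\beta=k^{-1/2}$ gives $Ck^{-1/2}$. For $k\ge\lambda^{-2}$, (3.2) supplies the exponential factor.

For the lower bound, reduce the ages to $(a-\eta)_+$ with $0\le\eta\le1$, and put $m=\lambda+\eta$. Primes refer to these ages. Proposition 1 gives $\|\chi'\|\lesssim1/m$, and (3.5) gives $\bar\chi'\gtrsim1/m$.

By the upper bound just proved, $\mathbf E'(|\mathcal C|;|\mathcal C|<k)\lesssim\sqrt k$. So $\mathbf E'(|\mathcal C|;|\mathcal C|\ge c_0m^{-2})\gtrsim1/m$ for a small constant $c_0$. The Cauchy–Schwarz inequality and (3.2) give
$$\mathbf P(|\mathcal C|\ge c_0m^{-2})\ge\mathbf P'(|\mathcal C|\ge c_0m^{-2})\gtrsim m^{-2}/m^{-3}=m.$$
As $\eta$ varies, this covers all $k\le c_0\lambda^{-2}$. ∎

### 6.2 From the torus to $\mathbb Z^d$

Let $B(r)=[-r,r]^d$. Drive the processes on $\mathbb T$ and on $\Lambda$ by the same clocks inside $B(n/3)$. Cut time into steps of length $\lambda^2$.

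For a step starting at time $s$, consider the torus edges that are occupied at time $s$ or ring during the step. Given $\mathcal F_s$, they form percolation with ages $a(s)+\lambda^2$. On $\{\tau>s\}$ it has $\|\chi\|\lesssim1/\lambda$, by (3.5). So by (3.2), with probability at least $1-e^{-cL}$, all its components have at most $\lambda^{-3}$ vertices, in every step.

On this event, suppose that the two processes agree inside $B(r)$ at the start of a step. A component meeting $B(r-2L\lambda^{-3})$ lies in $B(r-L)$. In both processes, all edges leaving it stay empty during the step. It therefore evolves identically in both.

The region of agreement loses $O(L\lambda^{-5})=o(n)$ in radius over all steps. So the processes agree on $B(n/4)$ up to time $\bar t$, and the origin has the same cluster in both. Theorems 1 and 2 follow on $\Lambda$. ∎
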